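\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rank}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\bo}{\partial M}
\newcommand{\Mint}{M^{\mathrm{int}}}

\title{Tensor tomography on analytic non-trapping manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

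\begin{document}

\begin{abstract}
We prove that the geodesic X-ray transform of symmetric tensor fields of any order is s-injective on every compact non-trapping real analytic Riemannian manifold of dimension at least three. Nothing is assumed about conjugate points, the topology, or the shape of the boundary. The same holds for surfaces with strictly convex boundary. This settles the analytic case of a conjecture of Paternain, Salo and Uhlmann. We also obtain a theorem for incomplete data, a stability estimate with a finite loss of derivatives, and s-injectivity for generic smooth non-trapping metrics.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\ge2$ with smooth non-empty boundary. We regard $M$ as a domain in a connected Riemannian manifold $(N,g)$ without boundary, and extend tensor fields on $M$ by zero. We call $g$ \emph{analytic} if $(N,g)$ can be chosen real analytic; $\bo$ need not be analytic. The X-ray transform of a symmetric tensor field $f$ of order $m\ge0$ is
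\[
If(\gamma)=\int\langle f(\gamma(t)),\dot\gamma^m(t)\rangle\,dt,
\]
where $\gamma$ runs over the maximal unit speed geodesic segments in $M$. We say that $M$ is \emph{non-trapping} if no geodesic remains in $M$ for all $t\ge0$. For $f\in L^2(M)$, the function $If$ is then defined almost everywhere on the set $\partial_-SM$ of inward unit vectors at $\bo$.

Let $d$ be the symmetrized covariant derivative and $\delta$ the divergence. Each $f\in L^2(M)$ splits orthogonally as $f=f^s+dv$ with $\delta f^s=0$ and $v\in H^1_0(M)$, and $I(dv)=0$; see \cite{Sh}. For $m=0$ one sets $v=0$. The transform is \emph{s-injective} if $If=0$ implies $f^s=0$. For $m=2$ this is the linearization of the lens rigidity problem. Paternain, Salo and Uhlmann \cite{PSU} conjectured that $I$ is s-injective whenever $M$ is non-trapping and $\bo$ is strictly convex; see also \cite[\S1]{MST}.

Stefanov and Uhlmann proved s-injectivity for analytic simple metrics \cite{SU05}. In \cite{SU08} they extended this to analytic metrics for which every covector is normal to a geodesic without conjugate points, under a topological condition. Mazzucchelli, Salo and Tzou \cite{MST} recover an analytic singularity of a function under a pointwise Bolker condition, and deduce the conjecture for functions on analytic surfaces. For smooth metrics, s-injectivity is known on simple surfaces \cite{PSU}, under curvature bounds that exclude conjugate points \cite{Sh,D}, and, for $n\ge3$, in the presence of a strictly convex foliation \cite{UV,SUV,dHUZ}. Such a foliation may fail to exist even on a simple manifold \cite{Am,L}.

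The difficulty with conjugate points is that singularities at different points can cancel in the data. On surfaces they do \cite{MSU}. For $n\ge3$ the normal operator has been analyzed under non-degeneracy assumptions on the conjugate points \cite{SU12,HU,HK}; see also the survey \cite{JR}. Our main result needs no such assumption.

\begin{theorem}\label{thm_main}
Let $(M,g)$ be analytic and non-trapping. Assume that $n\ge3$, or that $n=2$ and $\bo$ is strictly convex. Then $I$ is s-injective on $L^2(M)$ for every $m\ge0$.
\end{theorem}

To our knowledge, the case $n\ge3$ is new even for functions and strictly convex boundaries.

\medskip
\paragraph{\bf Example.} The non-trapping assumption cannot be omitted. Let $M$ be a cap of the round sphere larger than a hemisphere. An odd function supported close to the equator has zero X-ray transform; see \cite[Example~2.5.5]{PSUb}.
\medskip

Trapping is allowed in the next theorem, which concerns incomplete data. Let $\Gamma$ be a set of non-constant geodesics $\gamma:[0,1]\to N$ with endpoints outside $M$, which is open in the topology given by the initial vectors. We may assume that $\Gamma$ is invariant under reversal. Write $I_\Gamma f$ for the integrals of $f$ over these geodesics. For $z=(x,\xi)\in T^*M\setminus0$, let $\Gamma_z$ be the space of pairs $(\gamma,t)\in\Gamma\times[0,1]$ with $\gamma(t)=x$ and $\xi(\dot\gamma(t))=0$.

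\begin{definition}
We call $\Gamma$ \emph{admissible} if each $z=(x,\xi)\in T^*M\setminus 0$ satisfies at least one of the following conditions.

(A) For some $(\gamma,t)\in\Gamma_z$, the Jacobi field with $J(t)=0$, $J'(t)=\xi$ has no other zero on $\gamma$.

(B) $\Gamma_z$ is not empty, and each of its elements can be joined to its reverse by a path in $\Gamma_z$.
\end{definition}

A complete set in the sense of \cite{SU08} satisfies (A) at every $z$. Condition (B) does not involve conjugate points. The \emph{topological condition} of \cite{SU08} requires every path in $M$ between boundary points to be homotopic, with fixed ends, to a concatenation of paths of two kinds. These are paths in $\bo$, and segments $\gamma\cap M$, $\gamma\in\Gamma$, that meet $\bo$ only at their ends and do so transversally.

\begin{theorem}\label{thm_partial}
Let $g$ be analytic and $\Gamma$ admissible. If $m\ge1$, assume also the topological condition. Then $I_\Gamma$ is s-injective on $L^2(M)$.
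\end{theorem}

This contains \cite[Theorem~1]{SU08}. The proof of Theorem~\ref{thm_main} also applies to $C^\infty$ singularities, and gives the following estimate. On surfaces with conjugate points, estimates with a finite loss of derivatives fail \cite{MSU}.

\begin{theorem}\label{thm_stab}
Let $n\ge3$, and let $(M,g)$ be analytic and non-trapping with strictly convex boundary. For every $m$ and every compact $K\subset\Mint$ there are $k$ and $C$ such that
\[
\|f^s\|_{L^2(M)}\le C\|If\|_{C^k(\partial_-SM)}
\]
for all smooth $f$ supported in $K$.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge3$, and let $\mathcal G$ be the set of all smooth non-trapping metrics on $M$, with the $C^\infty$ topology. For $g$ in a residual subset of $\mathcal G$, the transform $I$ is s-injective on $H^1(M)$ for all $m$.
\end{corollary}

We do not prove the conjecture for every smooth metric. We also do not determine $k$ in Theorem~\ref{thm_stab}, or show that the set in Corollary~\ref{cor} is open.

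The idea of the proof is as follows. Suppose that $If=0$, and take the last singularity $(x,\xi)$ in a group of singularities cancelling along a geodesic. It is cancelled from behind. If $n\ge3$, the direction $\theta$ of the geodesic can be rotated to $-\theta$ within $\xi^\perp$. If cancellation from behind persists during the rotation, the singularity is also cancelled from the front, so it was not the last one. Wave front sets are too coarse to express this persistence, since the cancelling singularities could fade out on one side of $x$ while others appear on the opposite side. In Section~\ref{sec_pers} we therefore assign a rank to a microfunction, using the microdifferential equations that it satisfies, and prove that singularities of minimal rank persist. This rests on the Noetherian property of analytic microdifferential operators and on Gabber's theorem.

\section{Preliminaries}

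\subsection{The transport equation}
Let $\pi:SN\to N$ be the unit sphere bundle, $X$ the geodesic vector field, $\phi_t$ its flow, and $\iota(x,\theta)=(x,-\theta)$. For a symmetric tensor $f$ of order $m$ put $\hat f(x,\theta)=\langle f(x),\theta^m\rangle$. Then $X\hat v=\widehat{dv}$. Let $\Pi$ be the fiberwise orthogonal projection onto polynomials in $\theta$ of degree at most $m-1$, with $\Pi=0$ if $m=0$. Set $w^\flat=w-\Pi w$. We will study the system
\begin{equation}\label{T}
Xw=\hat f,\qquad \iota^*w=(-1)^{m-1}w .
\end{equation}
By the second equation, $\Pi w=\hat v$ for a unique symmetric tensor $v$ of order $m-1$.

\begin{lemma}\label{lem_T}
Let $g$ be smooth and non-trapping, and let $f\in L^2(M)$. Then $If=0$ if and only if $Xw=\hat f$ has a solution $w\in L^2(SN)$ supported in $SM$. This solution satisfies \eqref{T}, and $\|w\|_{L^2}\le L\|\hat f\|_{L^2}$, where $L$ bounds the lengths of the geodesics in $M$. If $w^\flat=0$, then $f^s=0$.
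\end{lemma}

\begin{proof}
The bound $L$ is finite by compactness. By Sard's theorem, almost every orbit in a flow box is transversal to $\partial SM$. Along such orbits, the only possible solution is the integral of $\hat f$ from the last entry into $M$. It is a solution precisely when it returns to zero at each exit. This gives the equivalence, the parity and the bound. If $w=\hat v$, then $f=dv$ in $N$. The symbol of $d$ is injective, so $v\in H^1(N)$. Since $v$ is supported in $M$, it belongs to $H^1_0(M)$.
\end{proof}

\subsection{Microdifferential operators}\label{sec_micro}
Let $G$ be a real analytic manifold. Let $\E$ be the sheaf on $S^*G$ of analytic microdifferential operators of finite order, that is, classical analytic pseudodifferential operators. Let $\E(k)$ consist of those of order at most $k$.

We work in one of two categories. In the \emph{analytic} one, $\WF$ is the analytic wave front set and $\C$ is Sato's sheaf of microfunctions. In the \emph{smooth} one, $\WF$ is the usual wave front set and $\C$ is the sheaf of distributions modulo microlocally smooth ones. In both, $\C$ is a sheaf of $\E$-modules, and a distribution defines a section of $\C$ whose support is its wave front set. The ring $\E$ is the same in the two cases.

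For $p\in S^*G$, let $\HH_p$ be the space of germs at $p$ of real-valued analytic functions homogeneous of degree $1$. It is a Lie algebra under the Poisson bracket. It is also a free module of rank one over the Noetherian local ring of germs of degree $0$. For $q\in\HH_p$, let $X_q$ be the projection of the Hamilton vector field of $q$ to $S^*G$.

We use the following known facts. For (M1)--(M3) see \cite[Ch.~II]{SKK}, \cite[Ch.~I]{Sch} and \cite[\S1]{KO}. For (M4) and (M5) see \cite{SKK,KKK} and, in the smooth category, \cite[\S26.1]{H}.

\begin{itemize}
\item[(M1)] The rings $\E_p$ and $\E_p(0)$ are left Noetherian, and elliptic operators are invertible.

\item[(M2)] (Division.) Let $P$ have order $1$, and let its principal symbol have a simple zero at $p$ as a function of one of the canonical coordinates $x_j$ or $\xi_j$. Every $A\in\E_p(k)$ is uniquely of the form $A_1P+A_2$ with the full symbol of $A_2$ independent of that coordinate. Here $A_1\in\E_p(k-1)$ and $A_2\in\E_p(k)$.

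\item[(M3)] (Normal form.) Let $q\in\HH_p$, $q(p)=0$, $X_q(p)\ne0$. There is a homogeneous analytic canonical transformation taking $q$ to $\xi_1$. It lifts to an isomorphism of the sheaves of rings $\E$, compatible with orders and principal symbols. In the new coordinates, for every square matrix $A$ over $\E_p(0)$ there is an invertible matrix $E$ over $\E_p(0)$ with $D_1E=E(D_1-A)$.

\item[(M4)] If $Q$ has principal symbol $q$ as in (M3) and $Qu=0$, then $\supp u$ is invariant under the flow of $X_q$.

\item[(M5)] On $G\times\R$, near a covector $(y,t;\eta,0)$ with $\eta\neq0$, the operator $\partial_t$ is surjective on germs of $\C$. Its kernel consists of the pull-backs $U\otimes1$, with $U\in\C_{(y,\eta)}$ uniquely determined.

\item[(M6)] (Gabber \cite{G}.) Let $F$ be a $\mathbf Z$-filtered ring such that $\gr F$ is a commutative Noetherian $\mathbf Q$-algebra. For every left ideal $\mathcal I$ of $F$, the radical of $\gr\mathcal I$ is closed under the Poisson bracket of $\gr F$.
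\end{itemize}

\section{Persistence of singularities of minimal rank}\label{sec_pers}

This section does not involve the metric. Modules are left $\E_p$-modules. An \emph{involutive ideal} is a submodule $\pp\subset\HH_p$, over the germs of degree $0$, with $\{\pp,\pp\}\subset\pp$. It is \emph{proper} if all its elements vanish at $p$. Involutive ideals satisfy the ascending chain condition.

\subsection{Regular directions}
Let $q\in\HH_p$, and let $Q\in\E_p(1)$ have symbol $q$. An operator is \emph{$q$-monic} if it has the form
\[
Q^l+A_1Q^{l-1}+\dots+A_l,\qquad A_j\in\E_p(0),\quad l\ge0 .
\]
Since $[Q,\E_p(0)]\subset\E_p(0)$, this does not depend on the choice of $Q$, and products of $q$-monic operators are $q$-monic. An element $u$ of a module is \emph{$q$-regular} if some $q$-monic operator annihilates it. This is regularity in the sense of Kashiwara and Oshima \cite{KO}. Put
\[
\rho(u)=\{q\in\HH_p;\ u\text{ is $q$-regular}\}.
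\]
Part (b) of the next lemma is close to the involutivity theorem of \cite{KM}.

\begin{lemma}\label{lem_rho}
(a) The $q$-regular elements of a module form a submodule.

(b) $\rho(u)$ is an involutive ideal, and it is proper if $u\ne0$.
\end{lemma}

\begin{proof}
By (M1), $u$ is $q$-regular if and only if it lies in a finitely generated $\E_p(0)$-module $\Lambda$ with $Q\Lambda\subset\Lambda$. Sums of such modules, and the modules $\E_p(k)\Lambda$, are of the same kind. This proves (a).

Let $\mathfrak g$ be the smallest involutive ideal containing $\rho(u)$. Let $F_1$ consist of the operators in $\E_p(1)$ with first order symbol in $\mathfrak g\otimes\mathbf C$. For $k\ge1$ let $F_k$ be spanned by products of $k$ elements of $F_1$, and for $k\le0$ let $F_k=\E_p(k)$. Then $F=\bigcup F_k$ is a filtered ring and $[F_k,F_l]\subset F_{k+l-1}$. The ring $\gr F$ is commutative. It is generated over the Noetherian ring $\gr_0F$ by one element of degree $-1$ and finitely many generators of $\gr_1F=\mathfrak g\otimes\mathbf C$. Hence it is Noetherian.

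Let $\mathcal I$ be the annihilator of $u$ in $F$. If $q\in\rho(u)$, a $q$-monic equation shows that $q\in\gr_1F$ lies in the radical of $\gr\mathcal I$. By (M6), that radical contains all of $\gr_1F$. Therefore $\gr_kF\subset\gr\mathcal I$ for large $k$, that is, $F_ku=F_{k-1}u$. So $F_{k-1}u$ is a finitely generated $\E_p(0)$-module that contains $u$ and is stable under $F_1$. Thus $\rho(u)=\mathfrak g$.

Finally, if $q(p)\ne0$, every $q$-monic operator is elliptic, and so only $0$ is $q$-regular.
\end{proof}

\begin{lemma}\label{lem_nf}
Let $q=\xi_1$ be as in (M3), and write $x=(x_1,x')$.

(a) If $u$ is $q$-regular, then $\E_pu$ is generated by finitely many elements annihilated by $D_1$.

(b) A left ideal of $\E_p$ containing $D_1$ is generated by $D_1$ and finitely many operators $B(x',D')$.
\end{lemma}

\begin{proof}
The vector $\mathbf u=(u,D_1u,\dots,D_1^{l-1}u)$ satisfies $(D_1-A)\mathbf u=0$ with $A$ of order $0$. The components of $E\mathbf u$ have the property in (a).

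For (b), note that every element of $\E_p/\E_pD_1$ is $q$-regular. By (M1) and (a), each submodule is generated by finitely many elements annihilated by $D_1$. By (M2), an element has a unique representative $B(x,D')$. It is annihilated by $D_1$ exactly when $B$ is independent of $x_1$.
\end{proof}

\subsection{Chains and their rank}
For an involutive ideal $\pp$, let $S(\pp)$ be the set of finite products of operators each of which is $q$-monic for some $q\in\HH_p\setminus\pp$. The empty product is allowed. An element $u$ is annihilated by a member of $S(\pp)$ if and only if $\E_pu$ has a finite filtration in which each quotient is $q$-regular for some $q\notin\pp$. This follows from Lemma~\ref{lem_rho}(a). The latter property passes to submodules, quotients and finite direct sums. Hence, in any module $Y$, these elements form a submodule $T_\pp Y$.

A \emph{chain} at $p$ is a finite non-empty sequence $c=(\pp_1,\dots,\pp_k)$ of proper involutive ideals. Write
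\[
S_i=S(\pp_i),\qquad S_{l,i}=S_lS_{l+1}\cdots S_i\quad(l\le i).
\]
Applying the previous paragraph to successive quotients, we see that the elements of a module annihilated by some member of $S_{l,i}$ form a submodule. Apply this to $(1,1)\in\E_p/\E_pH\oplus\E_p/\E_pH'$. We obtain:
\begin{equation}\label{ore}
\text{any $H,H'\in S_{l,i}$ have a common left multiple in $S_{l,i}$.}
\end{equation}
Define submodules $0=\B_0\subset\B_1\subset\dots\subset\B_k$ of $\C_p$ by
\[
\B_i=\{u\in\C_p;\ Hu=0\text{ for some }H\in S_{1,i}\}.
\]

\begin{definition}
The chain $c$ \emph{detects} $u\in\C_p$ if $u\notin\B_k$. We set
\[
\rk c=\dim\{X_q(p);\ q\in\pp_1\cap\dots\cap\pp_k\},\qquad
r(u)=\min\{\rk c;\ c\text{ detects }u\},
\]
with $r(0)=\infty$.
\end{definition}

The following properties are immediate.
\begin{itemize}
\item[(C1)] If $c$ detects $u+u'$, it detects $u$ or $u'$.
\item[(C2)] If $c$ detects $u$, so does every non-empty subsequence of $c$.
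\item[(C3)] If $c$ detects $u$, then $\rho(u)\subset\pp_i$ for all $i$.
\end{itemize}

Call a non-zero module $Y$ \emph{uniform with ideal $\rr$} if $\rho(y)=\rr$ for all non-zero $y\in Y$. In that case
\begin{equation}\label{unif}
T_\pp Y=0\quad\text{if }\pp\supset\rr,\qquad T_\pp Y=Y\quad\text{otherwise}.
\end{equation}
Every non-zero module has a uniform submodule: take the one generated by a non-zero $y$ with $\rho(y)$ maximal. Apply this to $\E_pu$ with $u\neq0$. The resulting chain $(\rr)$ detects $u$, so
\[
r(u)<\infty\quad\text{for }u\ne0 .
\]

Let $c$ be a chain and $q\in\HH_p$. We say that $u\in\C_p$ is \emph{$i$-tame} if, for each $l$ with $1\le l\le i$, there is $H\in S_{l,i}$ such that $Hu$ is $q$-regular modulo $\B_{l-1}$. For fixed $c$, $q$ and $i$, the $i$-tame germs form a submodule.

\begin{lemma}\label{lem_refine}
Every chain detecting $u$ is a subsequence of a chain $(\pp_1,\dots,\pp_k)$ that detects $u$ and for which $u$ is $k$-tame for all $q\in\pp_1\cap\dots\cap\pp_k$.
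\end{lemma}

\begin{proof}
For a finitely generated module $Y$, let $\Theta(Y)$ be the set of involutive ideals $\pp$ with $T_\pp Y\ne Y$. By (M1), $Y$ has a finite filtration with uniform quotients. Let $\rr_1,\dots,\rr_s$ be their ideals. By \eqref{unif}, $\Theta(Y)$ consists of the involutive ideals containing some $\rr_a$. So its minimal elements are finite in number and proper. Moreover, $Y$ is $q$-regular for every $q$ lying in all of these minimal elements.

Upward closed sets of involutive ideals generated by finitely many elements satisfy the descending chain condition. Indeed, a strict decrease replaces one or more minimal elements by finitely many strictly larger ideals. By K\"onig's lemma and the ascending chain condition, this cannot happen infinitely often.

Let $c=(\pp_1,\dots,\pp_k)$ be any chain detecting $u$, and fix $l\in\{1,\dots,k\}$. For $H\in S_{l,k}$, let $Y_H$ be the submodule of $\C_p/\B_{l-1}$ generated by $Hu$. It is not zero. By \eqref{ore}, any two of these modules contain a third. Hence one of the sets $\Theta(Y_H)$ is contained in all the others. Call it $\Theta_l$, and choose $H_l$ with $\Theta(Y_{H_l})=\Theta_l$. By the definitions, a proper $\pp$ belongs to $\Theta_l$ if and only if
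\begin{equation}\label{insert}
(\pp_1,\dots,\pp_{l-1},\pp,\pp_l,\dots,\pp_k)\quad\text{detects }u .
\end{equation}

Give the position $l$ the weight $(\Theta_l,\nu_l)$, where $\nu_l$ is the number of minimal elements of $\Theta_l$ that do not occur in $c$. The lexicographic order on weights is well founded. If $\nu_l>0$, insert one of the missing minimal elements as in \eqref{insert}. Position $l$ is thereby replaced by two positions. By \eqref{insert} and (C2), their sets $\Theta$ are contained in $\Theta_l$. If one of them equals $\Theta_l$, its number $\nu$ has dropped. So both new weights are strictly smaller than the old one. For the same reason, the weights of the other positions do not increase. By K\"onig's lemma the process stops.

At the end, all minimal elements of each $\Theta_l$ occur in the chain. Thus $Y_{H_l}$ is $q$-regular for every $q\in\bigcap\pp_i$, as required.
\end{proof}

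\subsection{Transport of chains}
Let $\pp$ be a proper involutive ideal at $p$, with generators $q_1,\dots,q_s$. At nearby points, let $\pp$ denote the ideal generated by the same functions. Let $q\in\pp$, and let $\psi_t$ be its Hamilton flow. Since $\{q,q_a\}=\sum c_{ab}q_b$, the functions $q_a\circ\psi_t$ solve a linear system of ordinary differential equations. They therefore generate the same ideal as the $q_a$. So $\psi_t$ preserves $\pp$.

Consequently a chain can be transported along a trajectory $\ell$ of $X_q$ whenever $q$ belongs to all of its ideals. Its rank does not change. Locally, the transported chain depends on $\ell$ but not on the choice of such a $q$.

If $q'\notin\pp$ at $p$, then $q'\notin\pp$ at the nearby points of $\ell$. Indeed, by Krull's intersection theorem, some finite jet of $q'$ at $p$ is not the jet of an element of $\pp$. The same is then true of $q'\circ\psi_t$ for small $t$. Hence a member of $S_i$ at $p$ belongs to $S_i$ at nearby points of $\ell$. It follows that, for a section $u$ of $\C$,
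\begin{equation}\label{open}
\text{the conditions ``$u\in\B_i$'' and ``$u$ is $i$-tame'' are open along $\ell$.}
\end{equation}

\begin{lemma}\label{lem_prop}
Let $\ell$ be a connected non-stationary arc of a trajectory of $X_q$. Let $c$ be a chain transported along $\ell$, with $q$ in all of its ideals. Let $i\ge1$, and let $u$ be a section of $\C$ along $\ell$ that is $i$-tame, for $c$ and $q$, at every point. Then $u\in\B_i$ either at all points of $\ell$ or at none.
\end{lemma}

\begin{proof}
We use induction on $i$. By \eqref{open} it is enough to show that the set where $u\in\B_i$ is closed. Let $p$ be in its closure.

Take the operators $H\in S_{l,i}$, $l=1,\dots,i$, given by tameness at $p$. Let $P\in S_i$ be a common left multiple of their last factors, which lie in $S_i$. Then $Pu$ is $q$-regular modulo $\B_{i-1}$, and it is $(i-1)$-tame if $i\ge2$. Near $p$, we have $Pu\in\B_i$ if and only if $u\in\B_i$. So we may replace $u$ by $Pu$.

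Use the coordinates of (M3), in which $\ell$ is an $x_1$-line. By Lemma~\ref{lem_nf}(a), there are finitely many $y\in\E_pu$ that generate $\E_pu$ modulo $\B_{i-1}$ and satisfy $D_1y\in\B_{i-1}$. It suffices to show that each such $y$ belongs to $\B_i$ at $p$. Choose an arc $\ell'\subset\ell$ around $p$ on which $y\in\E u$ and $D_1y\in\B_{i-1}$. If $i\ge2$, choose it so that $u$ is also $(i-1)$-tame on it. Then choose $p'\in\ell'$ at which $u\in\B_i$.

The left ideal
\[
\mathcal I=\{A\in\E_{p'};\ Ay\in\B_{i-1}\text{ at }p'\}
\]
contains $D_1$ and some $P'\in S_i$. By Lemma~\ref{lem_nf}(b) it is generated by $D_1$ and operators $B_b(x',D')$. Since these do not depend on $x_1$, they are defined along all of $\ell'$. The sections $B_by$ belong to $\B_{i-1}$ at $p'$, and we claim that they do so at $p$ as well. If $i=1$, they are annihilated by $D_1$, and the claim follows from (M4). If $i\ge2$, they are $(i-1)$-tame on $\ell'$, and it follows from the induction hypothesis.

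Let $P''$ be the translate of $P'$ in the variable $x_1$ from $p'$ to $p$. It lies in the left ideal of $\E_p$ generated by $D_1$ and the $B_b$. Hence $P''y\in\B_{i-1}$ at $p$. The translation is the flow of $q$ and preserves $\pp_i$, so $P''\in S_i$ at $p$. Thus $y\in\B_i$ at $p$.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{pr_pers}
Let $\ell$ be a connected non-stationary arc of a trajectory of $X_q$. Let $c$ be a chain transported along $\ell$, with $q$ in all of its ideals. Let $u$ be a section of $\C$ along $\ell$ with $r(u)\ge\rk c$ at every point. Then $c$ detects $u$ either at all points of $\ell$ or at none.
\end{proposition}

\begin{proof}
By \eqref{open}, the set where $c$ detects $u$ is closed. We show that it is open. Let $c$ detect $u$ at $p$, and let $c'$ be the longer chain given by Lemma~\ref{lem_refine}. Let $\qq$ and $\qq'\subset\qq$ be the intersections of the ideals of $c$ and of $c'$. Since $c'$ detects $u$,
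\[
\rk c\le r(u)\le\rk c'\le\rk c .
\]
Denote the common value by $r$.

We claim that, near $p$, the arc $\ell$ is also a trajectory of some $q'\in\qq'$. The argument is the one used for Nagano's theorem. Choose $q_1,\dots,q_r\in\qq'$ with $X_{q_j}(p)$ independent, and let $\psi^j_t$ be their flows. The points $\psi^1_{t_1}\circ\dots\circ\psi^r_{t_r}(p)$, with $t_1,\dots,t_r$ small, form an analytic submanifold $L$ of dimension $r$. These flows preserve $\qq$. So $\qq$ vanishes on $L$, and the vectors $X_h$, $h\in\qq$, span a space of dimension $r$ at each point of $L$. This space contains the coordinate vectors $\partial/\partial t_j$, because each of them is the push-forward of $X_{q_j}$ under flows preserving $\qq$. It is therefore the tangent space to $L$. Hence $X_q=\sum a_jX_{q_j}$ on $L$, with $a_j$ analytic. Extend the $a_j$ to a neighborhood of $p$, and put $q'=\sum a_jq_j\in\qq'$. The $q_j$ vanish on $L$, so $X_{q'}=X_q$ on $L$. This proves the claim.

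Transport $c'$ along $\ell$ by the flow of $q'$. On the subsequence $c$ this agrees with the given transport. By Lemma~\ref{lem_refine} and \eqref{open}, the hypothesis of Lemma~\ref{lem_prop} holds for $c'$ and $q'$ on an arc around $p$, with $i$ the length of $c'$. So $c'$ detects $u$ on that arc. By (C2), so does $c$.
\end{proof}

\section{S-injectivity for analytic non-trapping metrics}\label{sec_inj}

In this section $(N,g)$ is analytic, and $f$ is a distributional symmetric tensor field of order $m$. Until the proof of Theorem~\ref{thm_main}, we work in either category.

\subsection{Singularities along a geodesic}
Let $\tau$ be the symbol of $-iX$, and let $\V\subset T^*SN\setminus0$ be the set of covectors $\pi^*\xi$. Then $\WF(\hat f)\subset\V$, and $\WF(\Pi w)\subset\V$ for any distribution $w$.

Use flow box coordinates $(y,t)\in G\times\R$, in which $X=\partial_t$ and $G$ is a manifold of oriented geodesics. Tangent vectors to $G$ at $y$ are normal Jacobi fields $K$ along $y$. A covector $\eta$ at $y$ is identified with a normal Jacobi field $J$ by
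\[
\eta(K)=\langle J',K\rangle-\langle J,K'\rangle ,
\]
as in \cite{MSU,HU}. Vertical vectors at $(y,t)$ correspond to $K(t)=0$. So $(y,t;\eta,0)\in\V$ if and only if $J(t)=0$, and this covector is then $\pi^*\xi$ with $\xi=J'(t)$. If $\eta\ne0$, the zeros of $J$ are simple, hence isolated.

Let $Xw=\hat f$ and $p=(y,\eta)$. If $J(t)\neq0$, then (M5) gives
\[
w=U\otimes1\quad\text{near }(y,t;\eta,0),\qquad U\in\C_p .
\]
The germ $U$ is constant in $t$ between consecutive zeros of $J$. As a germ on the space of geodesics, it is independent of the flow box. In particular $r(U)$ is well defined. At a zero $t_0$ of $J$, let $U_-$ and $U_+$ be the values of $U$ just before and just after $t_0$.

More generally, let $\Phi$ be a germ of $\C$ at $(y,t_0;\eta,0)\in\V$ that is supported in $\V$. Solve $\partial_tW=\Phi$, write $W=W_\pm\otimes1$ for small $\pm(t-t_0)>0$, and put
\[
\J\Phi=W_+-W_-\in\C_p .
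\]
By (M5), this does not depend on $W$. The map $\J$ commutes with operators $A(y,D_y)\in\E_p$, and $\J(\partial_t\Phi)=0$. We have
\begin{equation}\label{jump}
U_+-U_-=u,\qquad\text{where }u:=\J\hat f .
\end{equation}
Note that $u$ depends only on the germ of $f$ at the point $\pi(y,t_0)$.

Fix $z=(x,\xi)\in T^*N\setminus0$. Let $B$ be a small strictly convex geodesic ball centered at $x$, without conjugate points. Let $G$ be the manifold of oriented geodesics meeting $B$. Over $B$, the manifold $\V\cap\{\tau=0\}$ consists of the triples $(x',\xi',\theta)$ with $\xi'(\theta)=0$, and has dimension $3n-2$. Its projection to $T^*G$ is injective because $B$ has no conjugate points. It is an immersion because the zeros of $J$ are simple. Call the image $\Sigma$. It has codimension $n-2$.

The canonical one-form of $T^*G$ restricts on $\Sigma$ to $\xi'\cdot dx'$. So the kernel of the symplectic form on $\Sigma$ is tangent to the fibers $(x',\xi')=\text{const}$, which have dimension $n-2$. Thus $\Sigma$ is coisotropic, and these fibers are its characteristic leaves. Let $\mathfrak j$ be the sheaf of real analytic functions of degree $1$ that vanish on $\Sigma$. Write
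\[
S_z=\{\theta\in S_xN;\ \xi(\theta)=0\},
\]
and let $p(\theta)\in S^*G$ be the point given by $(x,\xi,\theta)$. The vectors $X_q$, $q\in\mathfrak j$, span the tangent spaces to $p(S_z)$. So every regular analytic arc in $p(S_z)$ is locally a trajectory of $X_q$ for some $q\in\mathfrak j$. The flows of such $q$ preserve $\mathfrak j$.

The next lemma plays the role of John's equations.

\begin{lemma}\label{lem_john}
At every point $p(\theta)$ we have $\mathfrak j\subset\rho(u)$. If $u$ vanishes at $p(\theta)$ for one $\theta\in S_z$, it does so for all $\theta\in S_z$.
\end{lemma}

\begin{proof}
We work near the covector $\pi^*\xi$ at $(x,\theta)$. Locally, $\hat f$ is a combination with analytic coefficients of the functions $f_\alpha\circ\pi$, where $f_\alpha$ are the components of $f$. Put
\[
\Lambda=\sum_\alpha\E(0)\,(f_\alpha\circ\pi),
\]
where $\E$ refers to $SN$. Let $V_1,\dots,V_{n-1}$ be an analytic frame of vertical vector fields. They annihilate $f_\alpha\circ\pi$, and their symbols define $\V$. Since $J'(t_0)\ne0$, we may assume that the symbol of $V_1$ has a simple zero in $t$.

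Divide first by $V_1$ and then by $D_t$, using (M2). Every $A\in\E(0)$ takes the form
\[
A=A_1V_1+D_tA_2+A_3(y,D_y),\qquad A_3\in\E_p(0).
\]
Here $D_t$ can be placed on the left because the remainder of the first division is independent of $t$. Hence $\J(A(f_\alpha\circ\pi))=A_3\J(f_\alpha\circ\pi)$. So $\J\Lambda$ is generated over $\E_p(0)$ by the finitely many germs $\J(f_\alpha\circ\pi)$, and it contains $u$.

Let $Q(y,D_y)$ have principal symbol $q\in\mathfrak j$. Then $q$ vanishes on $\V\cap\{\tau=0\}$. The symbols of $D_t,V_1,\dots,V_{n-1}$ define this manifold and have independent differentials. Therefore
\[
Q=\sum B_jV_j+D_tB_0+C
\]
with $B_j$ and $C$ of order $0$. It follows that $Q\J(f_\alpha\circ\pi)=\J(C(f_\alpha\circ\pi))\in\J\Lambda$. Thus $\J\Lambda$ is stable under $Q$, and $u$ is $q$-regular.

By Lemma~\ref{lem_nf}(a) and (M4), the support of $u$ is invariant under the flows of $\mathfrak j$. This proves the last statement for $n\ge3$, since $S_z$ is then connected. For $n=2$ it follows from $\iota^*\hat f=(-1)^m\hat f$.
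\end{proof}

\begin{lemma}\label{lem_rot}
Let $\theta(s)$, $0\le s\le1$, be a path in $S_z$ made of finitely many regular analytic arcs. Let $U_\pm(s)$ be sections of $\C$ along the path $p(\theta(s))$ satisfying \eqref{jump}. Suppose that $r(U_-(s))\ge r$ for all $s$, and that
\[
r(U_-(0))=r<r(U_+(0)).
\]
Then $r(U_-(1))=r$.
\end{lemma}

\begin{proof}
Let $c$ be a chain of rank $r$ that detects $U_-(0)$. It does not detect $U_+(0)$, so it detects $u$ by (C1). By (C3) and Lemma~\ref{lem_john}, all of its ideals contain $\mathfrak j$. Divide the path into finitely many trajectories of functions in $\mathfrak j$. The chain can be transported along each of them in turn, and its ideals continue to contain $\mathfrak j$. By Proposition~\ref{pr_pers}, it detects $U_-(s)$ for all $s$.
\end{proof}

\subsection{Local recovery of singularities}
Since $\delta d$ is elliptic, we can write $f=f'+dv$ near $x$, with $\delta f'=0$. For $m=0$ we take $f'=f$.

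\begin{lemma}\label{lem_loc}
(a) If $u=0$ at $p(\theta)$ for all $\theta\in S_z$, then $z\notin\WF(f')$.

(b) Let $Xw=\hat f$ near $S_xN$. If $U_\pm=0$ at $p(\theta)$ for all $\theta\in S_z$, then for every $\theta\in S_xN$ the covector $\pi^*\xi$ at $(x,\theta)$ is not in $\WF(w^\flat)$.
\end{lemma}

\begin{proof}
(a) We have $\J\widehat{dv}=\J\partial_t\hat v=0$, so $\J\widehat{f'}=u$. Let $h=\chi f'$, where $\chi\in C_0^\infty(B)$ equals $1$ near $x$. Let $I_B$ be the X-ray transform of $B$. The function $\int_{-\infty}^t\hat h$ equals $0$ before the geodesic meets $\supp h$, and $I_Bh$ after it has left $\supp h$. The Jacobi field of $p(\theta)$ has only one zero in $B$. So \eqref{jump} shows that $I_Bh=u=0$ in $\C_{p(\theta)}$ for all $\theta\in S_z$.

Consider the normal operator
\[
\mathcal Nh(x')=\int_{S_{x'}N}\theta^{m}\,I_Bh(\gamma_{x',\theta})\,d\theta .
\]
The rules for wave front sets of pull-backs and fiber integrals \cite[\S\S8.2, 8.5]{H} give $z\notin\WF(\mathcal Nh)$. In $B$, the operator $\mathcal N$ is an analytic pseudodifferential operator of order $-1$; see \cite[\S3]{SU05}. That reference treats $m=2$. In polar coordinates, changing $m$ changes only an analytic factor of the kernel, so the same proof applies. The principal symbol at $z$ is a positive multiple of
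\[
a\longmapsto\int_{S_z}\langle a,\theta^m\rangle\,\theta^m\,d\theta .
\]
If it annihilates $a$, then $a$ vanishes on $\xi^\perp$. If the contraction of $a$ with $\xi$ vanishes too, then $a=0$. So the system $(\mathcal N,\delta)$ has injective principal symbol at $z$. Since $\delta h=0$ near $x$, we get $z\notin\WF(h)$.

(b) By \eqref{jump}, part (a) applies. Put $w'=w-\hat v$. Then $Xw'=\widehat{f'}$ vanishes microlocally at $\pi^*\xi$, over every $\theta\in S_xN$. If $\xi(\theta)\ne0$, then $X$ is elliptic there, so $w'$ vanishes microlocally too. If $\xi(\theta)=0$, then $w'=U'\otimes1$ there by (M5). Since $\WF(\hat v)\subset\V$, we have $U'=U_+=0$. Thus $\pi^*\xi\notin\WF(w')$ over all $\theta$. The operator $\Pi$ is built from analytic multiplications, fiber integration and $\pi^*$, so the same is true of $\Pi w'$. Finally, $w^\flat=w'-\Pi w'$.
\end{proof}

\subsection{Absence of cancellation}

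\begin{proposition}\label{pr_reg}
Let $n\ge3$. Let $\OO\subset N$ be an open set such that every geodesic of $N$ reaches $\OO$ at some time $t\ge0$. Let $w$ be a distribution on $SN$ satisfying \eqref{T}. If $w^\flat$ is analytic over $\OO$, then it is analytic on $SN$. If it is smooth over $\OO$, then it is smooth on $SN$.
\end{proposition}

\begin{proof}
We work in the corresponding category. We claim that $U=0$ at every covector in $\{\tau=0\}\setminus\V$. If not, let $r<\infty$ be the least value of $r(U)$ over all these covectors.

Choose a geodesic, a Jacobi field $J$ and a time at which this value is attained. Follow the geodesic forward until it lies in $\OO$. There $\WF(w)\subset\V$, so $r(U)=\infty$. On the way $J$ has finitely many zeros, and $r(U)$ is constant between them. So at one of these zeros,
\begin{equation}\label{last}
r(U_-)=r<r(U_+).
\end{equation}
Let $\pi^*\xi$, at the point $(x,\theta)$, be the covector at this zero, and let $z=(x,\xi)$.

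Since $n\ge3$, a half great circle in $S_z$ joins $\theta$ to $-\theta$. Along it $U_\pm$ are sections of $\C$, and $r(U_-)\ge r$ by the choice of $r$. Lemma~\ref{lem_rot} gives $r(U_-)=r$ at $p(-\theta)$.

The map $\iota$ commutes with $\pi$, reverses the flow, and preserves $w$ up to sign. It induces an analytic diffeomorphism of $G$ that takes $p(-\theta)$ to $p(\theta)$. Up to sign, it takes the germ $U_-$ at $p(-\theta)$ to the germ $U_+$ at $p(\theta)$. So $r(U_+)=r$ at $p(\theta)$. This contradicts \eqref{last} and proves the claim.

By the claim, and by ellipticity of $X$ where $\tau\ne0$, we have $\WF(w)\subset\V$. Hence $\WF(w^\flat)\subset\V$. By Lemma~\ref{lem_loc}(b), $\WF(w^\flat)$ does not meet $\V$ either.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $If=0$, and let $w$ be as in Lemma~\ref{lem_T}. We need to show that $w^\flat=0$.

If $n\ge3$, apply Proposition~\ref{pr_reg} with $\OO=N\setminus M$. It shows that $w^\flat$ is analytic on the connected manifold $SN$. Since it vanishes over $\OO$, it vanishes everywhere.

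Let $n=2$. We adapt the argument used in \cite{MST} for functions. A compact non-trapping surface with strictly convex boundary carries a smooth strictly convex function $\varphi$ \cite{BGL}. Suppose that $K=\pi(\supp w^\flat)$ is not empty, and let $x$ maximize $\varphi$ on $K$. Put $\xi=d\varphi(x)$. If $\xi$ were zero, $x$ would be an isolated point of $K$, which is impossible since $w^\flat\in L^2$.

For $\theta\in S_{(x,\xi)}$, the geodesic $\gamma_{x,\theta}(t)$ lies outside $K$ for small $t\ne0$. There $w=\Pi w$, so $U_\pm=0$. By Lemma~\ref{lem_loc}(b), $\pi^*\xi$ is not in the analytic wave front set of $w^\flat$ over any point of $S_xN$. But $\pi^*\xi$ is an exterior normal to $\supp w^\flat$ at one of these points. Exterior normals to the support belong to the analytic wave front set \cite[Theorem~8.5.6]{H}. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm_partial} and \ref{thm_stab}, and of Corollary~\ref{cor}}

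\begin{proof}[Proof of Theorem~\ref{thm_partial}]
We work in the analytic category. Let $I_\Gamma f=0$. In a flow box along $\gamma\in\Gamma$, let $w_\gamma$ be the solution of $Xw_\gamma=\hat f$ that vanishes near the initial point. It vanishes near the final point as well. Solutions belonging to nearby elements of $\Gamma$ agree, and reversal of $\gamma$ replaces $w_\gamma$ by $(-1)^{m-1}\iota^*w_\gamma$. The germs $U$ are defined from $w_\gamma$ as before.

\emph{Step 1: all the germs $U$ vanish.}
If $z$ satisfies (A), then $U_\pm=0$ for the pair in that condition. By \eqref{jump} and Lemma~\ref{lem_john}, $u=0$ on all of $p(S_z)$.

Suppose that some $U$ is not zero. Let $r$ be the least value of $r(U)$ over all $\gamma\in\Gamma$, all non-zero normal Jacobi fields along $\gamma$, and all times. As before, there is a zero of a Jacobi field at which \eqref{last} holds. There $u\ne0$, so the corresponding $z$ lies over $M$ and satisfies (B).

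Join the pair to its reverse in $\Gamma_z$. Divide the path into short pieces, on each of which $U_\pm$ come from a single $w_\gamma$. Since $\Gamma$ is open, we can replace the path of directions on each piece by a short great circle arc in $S_z$, or by a point. Lemma~\ref{lem_rot} and the symmetry $\iota$ now contradict \eqref{last}, as in Proposition~\ref{pr_reg}.

\emph{Step 2: local potentials.}
Every $\Gamma_z$ is non-empty. By Step 1 and Lemma~\ref{lem_john}, $u=0$ on $p(S_z)$ for all $z$. By Lemma~\ref{lem_loc}(a), near each point $f=f'+dv$ with $f'$ analytic.

Fix $\gamma\in\Gamma$ and a point on it. Near the unit tangent of $\gamma$ at that point, $X(w_\gamma-\hat v)$ is analytic. So the analytic wave front set of $w_\gamma-\hat v$ lies in $\{\tau=0\}$ and is invariant under the flow. By Step 1 it is contained in $\V$ over $\gamma$. The zeros of Jacobi fields are isolated, so it is empty over $\gamma$. Thus $w_\gamma-\hat v$ is analytic near that unit tangent.

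Consider the set of $t$ such that, near the unit tangent at $\gamma(t)$, we have $w_\gamma=\hat v_\gamma$ for some tensor $v_\gamma$ of order $m-1$. This set is open and contains $0$. It is also closed. To see this, extend the analytic function $w_\gamma-\hat v$ homogeneously of degree $m-1$ in $\theta$. If its $\theta$-derivatives of order $m$ vanish on an open subset of a connected neighborhood, they vanish on the whole neighborhood.

So $f=dv_\gamma$ along $\gamma$. The potential $v_\gamma$ vanishes before $\gamma$ first enters $M$ and after it last leaves $M$. If $m=0$, this says that $f=0$ near $\gamma$, and the proof is finished.

\emph{Step 3: a global potential.}
This step follows the continuation argument of \cite{SU08}. Two local potentials of $f$ differ by a Killing tensor. Killing tensors of a given order correspond to the parallel sections of a vector bundle with a connection \cite{BCEG}, and the connection is analytic when $g$ is. So germs of Killing tensors continue uniquely along all paths. Since local potentials exist everywhere, they also continue uniquely along all paths. The result depends only on the homotopy class of the path.

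At each point of $\bo$ there is a unique germ $v_0$ of a potential that vanishes outside $M$. It is the continuation of the zero potential from the exterior. Continuation along a path in $\bo$ takes $v_0$ to $v_0$. By Step 2, so does continuation along the segments $\gamma\cap M$ in the topological condition. Hence this holds for every path in $M$ between boundary points. Continuation of $v_0$ therefore defines a single-valued $v$ on $N$, supported in $M$, with $dv=f$. As in Lemma~\ref{lem_T}, $v\in H^1_0(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_stab}]
Choose a collar $\OO=\{\operatorname{dist}(\cdot,\bo)<\varepsilon\}$ such that $\bar\OO$ misses $K$ and the level sets of the distance in $\bar\OO$ are strictly convex.

Let $E$ be the space of all $W\in L^2(SM)$ such that $\Pi W=0$, $W$ is smooth over $\bar\OO$, and $W$ satisfies \eqref{T} in the interior for some distributional tensor. With the $L^2$ norm and the $C^k$ norms over $\bar\OO$, it is a Fr\'echet space. By the smooth case of Proposition~\ref{pr_reg}, applied in $\Mint$, we have $E\subset C^\infty(SM)$. The closed graph theorem gives $k\ge1$ with
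\[
\|W\|_{H^1(SM)}\le C\big(\|W\|_{L^2(SM)}+\|W\|_{C^k(S\bar\OO)}\big),\qquad W\in E.
\]

The $L^2$ term can be dropped. Otherwise there are $W_j\in E$ with $\|W_j\|_{L^2}=1$ and $\|W_j\|_{C^k(S\bar\OO)}\to0$. They are bounded in $H^1$, so a subsequence converges in $L^2$ to a non-zero $W\in E$ that vanishes over $\OO$. The analytic case of Proposition~\ref{pr_reg} forces $W=0$, a contradiction.

Now let $f$ be smooth and supported in $K$, and set
\[
w(x,\theta)=\frac12\int_{t<0}\hat f(\phi_t(x,\theta))\,dt-\frac12\int_{t>0}\hat f(\phi_t(x,\theta))\,dt ,
\]
where the integrals are taken within $M$. This is a smooth solution of \eqref{T}. If $x\in\bar\OO$, one of the two half geodesics misses $K$, by convexity. So $w=\pm\frac12If(\gamma_{x,\theta})$ locally over $\bar\OO$. Geodesics meeting $K$ are uniformly transversal to $\bo$. Therefore
\[
\|w\|_{C^k(S\bar\OO)}\le C\|If\|_{C^k}.
\]

Write $\Pi w=\hat v$. Then $w^\flat\in E$ and $Xw^\flat=\widehat{f-dv}$. Hence
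\[
\|f-dv\|_{L^2(M)}+\|v\|_{C^1(\bar\OO)}\le C\|If\|_{C^k}.
\]
Let $\chi$ be a smooth function supported in $\OO$ and equal to $1$ near $\bo$. Since $(1-\chi)v\in H_0^1(M)$,
\[
\|f^s\|_{L^2}\le\|f-d((1-\chi)v)\|_{L^2}\le\|f-dv\|_{L^2}+\|d(\chi v)\|_{L^2}\le C\|If\|_{C^k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By compactness, $\mathcal G$ is open, and the bound $L$ in Lemma~\ref{lem_T} is locally uniform on it. Fix an analytic structure on $N$. The analytic metrics are dense in $\mathcal G$.

Let $\mathcal G_{m,k}$ be the set of $g\in\mathcal G$ for which there is a tensor $f$ of order $m$ with
\[
\delta_gf=0,\qquad I_gf=0,\qquad\|f\|_{L^2}=1,\qquad\|f\|_{H^1}\le k .
\]
Here the norms are taken with respect to a fixed metric.

This set is closed in $\mathcal G$. Indeed, let $g_j\to g$ with corresponding tensors $f_j$. Extend the metrics to $N$ so that they still converge, and identify their sphere bundles by radial projection. Along a subsequence, $f_j\to f$ in $L^2$ and weakly in $H^1$, and the solutions $w_j$ of Lemma~\ref{lem_T} converge weakly in $L^2$. The limit is supported in $SM$ and solves $Xw=\hat f$. So $I_gf=0$, and the other three conditions clearly pass to the limit.

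By Theorem~\ref{thm_main}, $\mathcal G_{m,k}$ contains no analytic metric, so it is nowhere dense. Let $g$ lie outside all the sets $\mathcal G_{m,k}$, and let $f\in H^1(M)$ satisfy $I_gf=0$. Then $f^s\in H^1(M)$ by elliptic regularity, and $I_gf^s=0$. Hence $f^s=0$.
\end{proof}

\end{document}
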